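\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{propo}{Proposition}[section]
\newtheorem{corol}[propo]{Corollary}
\newtheorem{theor}[propo]{Theorem}
\newtheorem{lemma}[propo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[propo]{Definition}
\theoremstyle{remark}
\newtheorem{remar}[propo]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\NA}{\mathcal{B}}
\newcommand{\YD}{\mathcal{YD}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}

\title[Weyl groupoids and polynomial growth]{Weyl groupoids of Nichols algebras of polynomial growth}
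\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a tuple of finite-dimensional irreducible Yetter--Drinfeld modules over an arbitrary Hopf algebra with bijective antipode, over an algebraically closed field of any characteristic. We prove that its Weyl groupoid is finite whenever its Nichols algebra has finite Gelfand--Kirillov dimension. A contraction reduces the problem to rank two. The main part of the paper solves the rank two case, with no assumption on the braiding.
\end{abstract}

\maketitle

\section{Introduction}

Nichols algebras are the building blocks of the lifting method for classifying Hopf algebras. Heckenberger \cite{H} attached a Weyl groupoid to Nichols algebras of diagonal type. Andruskiewitsch, Heckenberger and Schneider \cite{AHS} extended the construction to tuples of irreducible Yetter--Drinfeld modules over any Hopf algebra with bijective antipode. A finite-dimensional Nichols algebra has a finite Weyl groupoid, and the finite Weyl groupoids were classified by Cuntz and Heckenberger \cite{CH}.

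To use this theory for Hopf algebras of finite Gelfand--Kirillov dimension, one needs to know that polynomial growth still forces the groupoid to be finite. For diagonal type in characteristic zero this was conjectured by Andruskiewitsch, Angiono and Heckenberger \cite[Conj.~1.5]{AAH1}. They proved it in rank two \cite{AAH2}, and Angiono and Garc\'ia Iglesias proved it in all ranks \cite{AG}. Both proofs depend on calculations with diagonal braidings. For non-abelian groups a related statement was conjectured by Andruskiewitsch \cite[Conj.~1.13]{A}. Here we answer the question for all Hopf algebras with bijective antipode.

\begin{theor}\label{main}
Let $H$ be a Hopf algebra with bijective antipode over an algebraically closed field. Let $M=(M_1,\dots,M_\theta)$ be a tuple of finite-dimensional irreducible Yetter--Drinfeld modules over $H$. If $\GK\NA(M)<\infty$, then $M$ admits all reflections and its Weyl groupoid is finite.
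\end{theor}

\begin{remar}
The difficulty lies in rank two. There the real roots $\beta$ of an infinite Weyl groupoid typically grow exponentially, and $\prod_\beta(1+t^\beta)$ has polynomial growth. So Theorem \ref{main} is not a statement about Weyl groupoids alone. One has to produce further roots, and for general $H$ there are no formulas for root vectors.
\end{remar}

Our reduction to rank two follows an idea of \cite[Sect.~3]{CH}: shrink the Dynkin diagram until a result in low rank applies. In \cite[Lemma 3.5]{CH} the rank is lowered by passing to a root subset. We pass to a quotient instead, which changes the Hopf algebra but leads directly to rank two. By \cite[Prop.~3.2]{CH}, the sum of a connected set of simple roots is a root. The centre of our proof is a loosely similar statement for two distant roots. If their modules do not centralize each other, then there are further nearby roots of small order modulo the lattice they span (Prop.~\ref{crit}). Polynomial growth leaves no room for these roots.

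Section \ref{sec:roots} recalls reflections and defines the roots we need. Section \ref{sec:high} reduces Theorem \ref{main} to rank two and gives some consequences. Section \ref{sec:two} treats rank two.

\section{Nichols algebras and their roots}\label{sec:roots}

\subsection{Reflections}
The field $\kk$ is algebraically closed, and $\YD(H)$ is the category of Yetter--Drinfeld modules over $H$, with braiding $c$. We write $[X]$ for the class of $X$ in the commutative Grothendieck ring of finite-dimensional objects. We say that $X$ \emph{centralizes} $Y$ if $c^2=\id$ on $X\ot Y$. The objects centralizing $Y$ are closed under tensor products, duals and subquotients.

Let $M$ be as in Theorem \ref{main} and $I=\{1,\dots,\theta\}$. The Nichols algebra $B=\NA(M)=\NA(\bigoplus_iM_i)$ is graded by $\NN_0^\theta$ with $\deg M_i=\al_i$. Let $\supp B$ be its set of degrees and $[B]=\sum_\eta[B_\eta]t^\eta$. The $\ell^1$-norm on $\ZZ^\theta$ is denoted by $|\cdot|$. We use the following facts, see \cite{AHS} and \cite[Ch.~4, 13]{HS}.

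\begin{enumerate}
\item[(N1)] Let $J\subseteq I$ and $M_J=(M_j)_{j\in J}$. Then $B\cong K_J\ot\NA(M_J)$ as graded objects, where $K_J$ is the algebra of right coinvariants. It is the Nichols algebra of the sum of the objects $L_j=(\ad\NA(M_J))(M_j)$, $j\notin J$, of $\YD(\NA(M_J)\#H)$.
\item[(N2)] Suppose that $c_{ij}=\max\{m\mid(\ad M_i)^m(M_j)\ne0\}$ is finite for all $j\neq i$. The \emph{reflection} $R_i(M)$ has the irreducible entries $M_i^*$ and $(\ad M_i)^{c_{ij}}(M_j)$. It has the same numbers $c_{ij}$, and $R_i^2(M)\cong M$. Moreover $\NA(R_i(M))\cong K_{\{i\}}\ot\NA(M_i^*)$, where the degrees of $K_{\{i\}}$ are changed by $s_i:\al_i\mapsto-\al_i$, $\al_j\mapsto\al_j+c_{ij}\al_i$.
\item[(N3)] If $\dim\NA(X)<\infty$, then its top component $\Lambda$ is one-dimensional, and multiplication into $\Lambda$ is a perfect pairing. Hence $[\NA(X)]=[\Lambda][\NA(X^*)]$.
\item[(N4)] $(\ad X)(Y)=0$ in $\NA(X\oplus Y)$ if and only if $X$ centralizes $Y$.
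\end{enumerate}

The tuple $M$ \emph{admits all reflections} if all iterated reflections are defined. Composing the maps $s_i$ assigns to each iterated reflection a basis of $\ZZ^\theta$, called a \emph{base}. The elements $\beta$ of the bases are the \emph{real roots}, and $M_\beta$ denotes the corresponding entry. The Weyl groupoid is finite if there are only finitely many real roots.

\subsection{Roots}
Choose a real linear form $f$ on $\ZZ^\theta$ such that the $f(\al_i)$ are linearly independent over $\QQ$. The slope $\mu(\eta)=f(\eta)/|\eta|$ separates the rays of $\NN_0^\theta$. Let $\Delta_\ep$ be the component of the coproduct of $B$ whose left degree is $\ep$, and put
\[ S_\eta=\{x\in B_\eta\mid\Delta_\ep x=0\text{ whenever }\mu(\ep)>\mu(\eta)\}. \]
The following is a Harder--Narasimhan version of the factorizations of Kharchenko \cite{Kh} and of Gra\~na and Heckenberger \cite{GH}. Subquotients of this kind also appear in \cite{AAH2}.

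\begin{propo}\label{factor}
We have $[B]=\prod_\delta\big(1+\sum_{n\ge1}[S_{n\delta}]t^{n\delta}\big)$, where $\delta$ runs over the primitive vectors in $\NN_0^\theta$.
\end{propo}
\begin{proof}
Fix $\delta$. Let $B^{\le}$ (resp.\ $B^{<}$) consist of the $x$ with $\Delta_\ep x=0$ for all $\ep\neq0$ with $\mu(\ep)>\mu(\delta)$ (resp.\ $\mu(\ep)\ge\mu(\delta)$). Filter $B^\le$ by $F_n=\{x\mid\Delta_{m\delta}x=0\text{ for }m>n\}$, so that $F_0=B^<$.

Let $x\in F_n$. By coassociativity, a nonzero component $\Delta_\ep$ of the left (resp.\ right) factor of $\Delta_{n\delta}x$ gives a nonzero component $\Delta_\ep x$ (resp.\ $\Delta_{n\delta+\ep}x$). Hence $\Delta_{n\delta}$ embeds $F_n/F_{n-1}$ into $S_{n\delta}\ot B^<$. Conversely, if $s\in S_{n\delta}$ and $y\in B^<$, then $sy\in F_n$ and $\Delta_{n\delta}(sy)=s\ot y$. So $[B^\le]$ is $[B^<]$ times the factor of $\delta$. In bounded degree only finitely many slopes occur, and the claim follows.
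\end{proof}

By induction on the degree, a power series with constant term $1$ has only one factorization into such series supported on rays. So the classes $[S_\eta]$ do not depend on $f$.

\begin{defin}
Put $[S_{-\eta}]=[S_\eta^*]$, and $[S_\eta]=0$ if $\eta$ has coordinates of both signs. Let $\sigma(\eta)=\dim S_\eta$ for $\eta\neq 0$. Let $\Sigma$ be the support of $\sigma$, and $\Sigma_+=\Sigma\cap\NN_0^\theta$.
\end{defin}

\begin{lemma}\label{inv}
(1) If $j\notin J$ and $\delta\in\al_j+\sum_{i\in J}\NN_0\al_i$, then $[S_\delta]=[(L_j)_\delta]$.

(2) If $R_i(M)$ is defined, then $[S_\eta(R_i(M))]=[S_{s_i\eta}(M)]$ for all $\eta$.
\end{lemma}
\begin{proof}
The factors with $\delta\in\sum_{i\in J}\NN_0\al_i$ multiply to $[\NA(M_J)]$, so the others multiply to $[K_J]$. Comparing coefficients gives (1). Part (2) follows from (N2) and the uniqueness of the factorization.
\end{proof}

For primitive $\delta$ let $w(\delta)=\log\big(1+\sum_{l=1}^{|\delta|}\sigma(l\delta)\big)$. We call $M$ \emph{sparse} if $\Sigma$ contains only $O(\log n)$ primitive vectors of norm at most $n$.

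\begin{lemma}\label{sparse}
(1) If $\GK B<\infty$, then $M$ is sparse, and more precisely
\begin{equation}\label{wsum}
\sum_{|\delta|\le n}w(\delta)=O(\log n).
\end{equation}

(2) If $M$ is sparse, then all $L_j$ in (N1) are finite-dimensional, and $M$ admits all reflections.
\end{lemma}
\begin{proof}
(1) There are at most $(n+1)^\theta$ positive $\delta$ with $|\delta|\le n$. By Prop.~\ref{factor}, the product of the numbers $e^{w(\delta)}$ is at most the dimension of $B$ in degrees up to $(n+1)^\theta n^2$.

(2) Since $\NA(M_J)$ is generated in degree one, an infinite-dimensional $L_j$ is nonzero in every positive total degree. By Lemma \ref{inv}(1), $\Sigma$ would contain a primitive vector of every positive norm. Hence each $L_j$ is finite-dimensional and each $R_i(M)$ is defined. It is again sparse by Lemma \ref{inv}(2).
\end{proof}

\section{Nichols algebras of rank $>2$}\label{sec:high}

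This section assumes the result in rank two, Theorem \ref{two}, which is proved independently in Section \ref{sec:two}.

\subsection{Contraction}
For finite root systems the following construction was studied by Cuntz and Lentner \cite{CL}.

\begin{lemma}\label{contract}
Assume $\GK B<\infty$. Let $i\ne j$ and $J=I\setminus\{i,j\}$. Then $(L_i,L_j)$ is a pair of finite-dimensional irreducible objects of $\YD(\NA(M_J)\#H)$, and its Nichols algebra has finite Gelfand--Kirillov dimension. If $\eta\in\Sigma_+$ and $(\eta_i,\eta_j)\ne0$, then the ray through $(\eta_i,\eta_j)$ meets the set $\Sigma$ of this pair.
\end{lemma}
\begin{proof}
The objects are finite-dimensional by Lemma \ref{sparse}. A nonzero subobject of $L_j$ contains a nonzero element on which $\NA(M_J)$ coacts trivially. Such an element is primitive in $B$, so it lies in $M_j$. Hence the subobject contains $M_j$ and equals $L_j$. The same holds for $L_i$.

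By (N1), the Nichols algebra of the pair is the subalgebra $K_J$ of $B$. Its Hilbert series arises from the factorization of $[K_J]$ by taking dimensions and setting $t_l=1$ for $l\in J$. Each factor remains supported on a ray and has nonnegative coefficients. This gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
All reflections exist by Lemma \ref{sparse}. By Lemma \ref{contract} and Theorem \ref{two}, each ratio $\eta_i:\eta_j$ takes only finitely many values on $\Sigma_+$. Hence $\Sigma$ lies on finitely many lines. The real roots are primitive, and they belong to $\Sigma$ by Lemma \ref{inv}(2).
\end{proof}

\subsection{Consequences}
If the Weyl groupoid is finite, then $B\cong\bigotimes_\beta\NA(M_\beta)$ as graded objects, where $\beta$ runs over the positive real roots. Moreover, the real roots then form a finite root system of a Cartan scheme \cite[Ch.~14]{HS}. This gives:

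\begin{corol}
The algebra $\NA(M)$ has finite Gelfand--Kirillov dimension if and only if $M$ admits all reflections, its Weyl groupoid is finite, and $\GK\NA(M_\beta)<\infty$ for all real roots $\beta$. In this case the irreducible components of the root system of rank at least two occur in \cite[Thm.~1.1]{CH}.
\end{corol}

\begin{remar}
For diagonal type this is \cite[Conj.~1.5]{AAH1} in every characteristic. Now let a non-abelian group be generated by the supports of two finite-dimensional irreducible objects which do not centralize each other. By \cite[Thm.~2.1]{HV}, a finite Weyl groupoid forces their Nichols algebra to be finite-dimensional, and their dimensions to be $(1,3)$, $(1,4)$, $(2,2)$, $(2,3)$ or $(2,4)$ up to order. The two orbits in the definition of a rack of type C support a pair whose dimensions are not in this list. Hence \cite[Conj.~1.13]{A} also holds.
\end{remar}

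\section{Nichols algebras of rank two}\label{sec:two}

A \emph{pair} is a tuple as in Theorem \ref{main} with $\theta=2$, over any Hopf algebra with bijective antipode and any algebraically closed field.

\begin{theor}\label{two}
If $M$ is a pair with $\GK\NA(M)<\infty$, then $\Sigma$ lies on finitely many lines.
\end{theor}

\subsection{The idea}
Suppose that a pair admits all reflections. Its bases are $\{\beta_{n+1},-\beta_n\}$, $n\in\ZZ$, where $\beta_0=-\al_2$, $\beta_1=\al_1$ and $\beta_{n-1}+\beta_{n+1}=c_n\beta_n$ with $c_n\in\NN_0$. We have $\det(\beta_n,\beta_{n+1})=1$. By Lemma \ref{inv}, no element of $\Sigma$ lies in the open cone spanned by $\beta_n$ and $\beta_{n+1}$, and
\begin{equation}\label{string}
\beta_{n+1}-l\beta_n\in\Sigma\qquad(0\le l\le c_n).
\end{equation}
If $\Sigma$ meets infinitely many lines, then the $\beta_n$ with $n\ge1$ and the $-\beta_n$ with $n\le0$ are distinct positive vectors.

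Only countably many functions $\sigma$ exist. We use this to replace a counterexample by one in which $\sigma$ is invariant under a hyperbolic matrix. Then $\Sigma$ is so thin that two distant real roots span a lattice which stays away from all other relevant elements of $\Sigma$. A study of Shapovalov determinants shows that the modules of such roots centralize each other, and this leads to a contradiction.

\subsection{Reduction to the periodic case}
We give the set of functions $\sigma$ the topology of pointwise convergence. By Prop.~\ref{factor}, this is coefficientwise convergence of Hilbert series.

\begin{lemma}\label{limit}
(1) The set of functions $\sigma$ of all pairs is countable.

(2) Let $M^{(n)}$ be pairs over $H$ whose entries have bounded dimension and whose functions $\sigma$ converge. Then the limit is the function of a pair over an uncountable field.
\end{lemma}
\begin{proof}
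(1) The Hilbert series is given by the ranks of the quantum symmetrizers. So it depends only on the dimensions of the entries and on the ideal of integer polynomials vanishing at the matrix entries of $c$. There are countably many such ideals.

(2) Fix a nonprincipal ultrafilter on $\NN$. The ultrapower $\kk'$ of $\kk$ is algebraically closed and uncountable. Sequences in $\YD(H)$ of bounded dimension, with morphisms taken modulo the ultrafilter, form a rigid braided abelian category. It has an exact faithful monoidal functor to finite-dimensional $\kk'$-vector spaces. By reconstruction \cite[Sect.~5.4, 8.3]{EGNO}, it is the category of finite-dimensional comodules over a coquasitriangular Hopf algebra with bijective antipode. These comodules are Yetter--Drinfeld modules with the same braiding and the same subobjects. Subobjects and ranks are computed termwise, so $(M^{(n)})_n$ is the required pair.
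\end{proof}

\begin{propo}\label{periodic}
Suppose that Theorem \ref{two} fails. Then there are a pair over an uncountable field and a matrix $g\in\SL_2(\ZZ)$ of trace $>2$ such that $\sigma\circ g=\sigma$ and $\Sigma$ is a finite union of $g$-orbits.
\end{propo}
\begin{proof}
Let $M$ be a counterexample. It admits all reflections by Lemma \ref{sparse}. As $n\to\infty$, the directions of the $\beta_n$ converge monotonically to a direction $\lambda$.

\emph{Step 1: good scales.} Let $w_i$ be the sum of the $w(\delta)$ with $2^i\le|\delta|<2^{i+1}$. By \eqref{wsum}, $w_0+\dots+w_i=O(i)$. Call $i$ \emph{good} if
\begin{equation}\label{good}
\sum_{|i'-i|\le l}w_{i'}\le C_0l\qquad\text{for all }l\ge1.
\end{equation}
For $i\in[N,2N)$ and $l\ge N$ this holds automatically when $C_0$ is large. The Hardy--Littlewood maximal inequality deals with $l<N$. So we can choose $C_0$ such that at least half of the integers in each interval $[N,2N)$ are good. Below, $C$ denotes constants independent of $i$.

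\emph{Step 2: bases at good scales.} Let $i$ be large and good, and $x=2^i$. Let $n$ be the last index with $|\beta_n|\le x$. The string \eqref{string} consists of primitive vectors, and it leads from $\beta_{n+1}$ to the negative vector $-\beta_{n-1}$. So every interval of length $|\beta_n|$ in $(0,|\beta_{n+1}|]$ contains the norm of a primitive element of $\Sigma$. Apply \eqref{good} to the ranges $(x/2,x]$ and $(x,|\beta_{n+1}|]$. We obtain
\[ x/C\le|\beta_n|\le x<|\beta_{n+1}|\le Cx. \]
By \eqref{good} again, $\dim M_{\beta_n}$ and $\dim M_{\beta_{n+1}}$ are bounded.

The angle between $\beta_m$ and $\beta_{m+1}$ is at most $C/(|\beta_m||\beta_{m+1}|)$. So the angles of $\beta_n$ and $\beta_{n+1}$ with $\lambda$ are at most $C\sum_{m\ge n}|\beta_m|^{-2}$. By \eqref{good}, this is at most $C/x^2$.

Let $u_i\in\SL_2(\ZZ)$ have the columns $\beta_{n+1},-\beta_n$. The entries of $u_i^{-1}u_{i'}$ are determinants of such columns, so they are at most $C2^{|i-i'|}$ in absolute value. Each matrix occurs as $u_i$ for a bounded number of $i$. The function $\sigma_i=\sigma\circ u_i$ belongs to a pair whose entries have bounded dimension.

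\emph{Step 3: a periodic limit.} Define the density of $E\subseteq\NN$ as an ultralimit of $|E\cap[N,2N)|/N$. It is finitely additive, and the good indices have density at least $1/2$. The closure of the set of all $\sigma_i$ is compact, and it is countable by Lemma \ref{limit}.

There are a point $\sigma_\infty$ of this closure and $\rho>0$ such that $\{i\mid\sigma_i\in U\}$ has density at least $\rho$ for every neighbourhood $U$ of $\sigma_\infty$. Otherwise we cover the $l$-th point by a neighbourhood of density less than $2^{-l-2}$, and a finite subcover gives a contradiction. By Lemma \ref{limit}, $\sigma_\infty$ belongs to a pair over an uncountable field.

Fix $r$. For every $U$ there are $r$ indices with $\sigma_i\in U$ in an interval of length at most $2r/\rho+1$. The matrices $u_i^{-1}u_{i'}$ between them lie in a finite set independent of $U$. Letting $U$ shrink, we find a fixed collection of such matrices which preserve $\sigma_\infty$. Since $r$ is arbitrary, the stabilizer of $\sigma_\infty$ in $\SL_2(\ZZ)$ is infinite. So it contains an element $g$ of infinite order, and we may assume that its trace is at least $2$.

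\emph{Step 4: growth of the limit.} Let $Q\ge2$, and consider the primitive $\delta$ with $|\delta|\le Q$. They satisfy $|u_i\delta|\le CQ2^i$. If $\delta,\delta'$ are independent, then $\beta_n$ is a combination of $u_i\delta$ and $u_i\delta'$ with coefficients at most $Q$ in absolute value. Hence $|u_i\delta|\ge2^i/(CQ)$, except for at most one pair $\pm\delta$. Now use \eqref{good} and pass to the limit. For all $N$ and $Q$ we get
\[ \sum_{|\delta|\le Q}\log\Big(1+\sum_{l\le N}\sigma_\infty(l\delta)\Big)\le C\log Q, \]
where at most one pair $\pm\delta$ is omitted from the sum.

If $g$ had trace $2$, then the orbit of $\al_1$ or of $\al_2$ would grow linearly and violate this bound. So $g$ has an eigenvalue $\kappa>1$, and its eigenlines are irrational. Every nonzero orbit has $(2+o(1))\log Q/\log\kappa$ elements of norm at most $Q$. Therefore the sum of $\log(1+\sum_{l\ge1}\sigma_\infty(l\delta))$ over the orbits of primitive vectors is finite. This proves the claim.
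\end{proof}

\subsection{Standard modules}
We recall a construction of highest weight theory, see for example \cite{RS}. Let $R$ be a connected graded Hopf algebra in $\YD(A_0)$, and $A=R\#A_0$. For $Y\in\YD(A_0)$, the \emph{standard module} $A\ot_{A_0}Y$ is an object of $\YD(A)$ with coaction
\begin{equation}\label{coact}
\varrho(a\ot y)=a_{(1)}y_{(-1)}\mathcal S(a_{(3)})\ot a_{(2)}\ot y_{(0)},
\end{equation}
where $\mathcal S$ is the antipode. In $\YD(A_0)$ it is $R\ot Y$. A graded object generated by its lowest component $Y$ is a quotient of this module.

Let $\vartheta:A\to R$ be the identity of $R$ tensored with the counit of $A_0$, and let $\mathrm{pr}:R\ot Y\to Y$ be the projection. The \emph{Shapovalov map} $(\vartheta\ot\mathrm{pr})\varrho$ is an endomorphism of $R\ot Y$ in $\YD(A_0)$, natural in $Y$. Its kernel, the \emph{radical}, is the largest subcomodule contained in positive degree, and it is a subobject in $\YD(A)$. If $R=\NA(U)$, then the quotient by the radical is $(\ad R)(Y)\subseteq\NA(U\oplus Y)$, because the latter has no primitive elements outside $Y$.

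Now let $M$ be a pair over an uncountable field, and $T=\Hom(\ZZ^2,\kk^\times)$. We replace $H$ by $H\ot\kk T$, where $\chi\in T$ acts on $M_i$ by $\chi(\al_i)$. This does not change $B$, and degrees become weights for $T$. Let $\kk_\chi$ be the one-dimensional object with trivial action and coaction by $\chi$, and put $X_\chi=X\ot\kk_\chi$. We use three cases of the construction:
\begin{itemize}
\item $V(X)$, with radical $J(X)$, for $R=B$ and $A_0=H$;
\item $V_1(X)$, with radical $J_1(X)$, for $R=\NA(M_1)$ and $A_0=H$;
\item $V^1(Y)$, with radical $J^1(Y)$ and Shapovalov map $\varphi_Y$, for $R=K_{\{1\}}$ and $A_0=A_1:=\NA(M_1)\#H$.
\end{itemize}
We have $V^1(V_1(X))=V(X)$. The description of the radicals shows that
\begin{equation}\label{stages}
J^1(V_1(X))=J(X)\qquad\text{if }J_1(X)=0.
\end{equation}
For homogeneous $X$ we say that $B_\eta\ot X$ has \emph{relative degree} $\eta$.

Replacing $X$ by $X_\chi$ multiplies each term of \eqref{coact} by the scalar $\chi(\deg a_{(3)})$, and its first tensor factor by $\chi$ on the right. So the Shapovalov maps are polynomial in $\chi(\al_1)$ and $\chi(\al_2)$. The terms in which $a_{(3)}$ lies in $A_0$ contribute the identity. In particular:
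\begin{enumerate}
\item[(S1)] If $\dim\NA(M_\delta)<\infty$, then the standard module of $X_\chi$ over $\NA(M_\delta)\#H$ has zero radical for all but finitely many values of $\chi(\delta)$.
\item[(S2)] For $Y=V_1(X_\chi)$, the map $\varphi_Y$ becomes the identity when we substitute $\chi(\al_2)=0$.
\end{enumerate}

The next lemma is the part of a Kac--Kazhdan formula \cite{KK} that we need. For finite root systems of diagonal type the full formula is due to Heckenberger and Yamane \cite{HY}. ``Very general'' means outside a countable set.

\begin{lemma}\label{curves}
Let $X$ be homogeneous and finite-dimensional. There are sets $E(\eta,X)\subseteq\kk^\times$, for $\eta\in\NN_0^2\setminus\{0\}$, with $|E(\eta,X)|\le\sigma(\eta)\dim X$ such that the following hold for every irreducible curve $Z\subseteq T$.
\begin{enumerate}
\item For very general $\chi\in Z$, the $B$-module $J(X_\chi)$ is generated in relative degrees $\eta$ for which $\chi(\eta)$ is constant on $Z$.
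\item Suppose that $J(X_\chi)$ is nonzero in relative degree $\eta'$ for very general $\chi\in Z$. Then there are $\eta$ and a rational $q\ge1$ such that $\eta'\in q\eta+\supp B$ and $\chi(\eta)\in E(\eta,X)$ for all $\chi\in Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On a Yetter--Drinfeld module consider the operator $u(v)=\mathcal S(v_{(-1)})v_{(0)}$. It preserves subobjects and satisfies $u(av)=\mathcal S^2(a)u(v)$. It is bijective on finite-dimensional components, with inverse $v\mapsto\mathcal S^{-2}(v_{(-1)})v_{(0)}$. On $B_\eta\ot X_\chi$ we have two such operators, one for $B\#H$ and one for $H$. They equal
\[ \chi(\deg X)^{-1}U_1\qquad\text{and}\qquad\chi(\deg X+\eta)^{-1}U_2, \]
with invertible $U_1,U_2$ independent of $\chi$.

Let $J'$ be the submodule of $J=J(X_\chi)$ generated by its components of relative degree $\ep$ with $|\ep|<|\eta|$. It is a Yetter--Drinfeld submodule. On the part of $J/J'$ of relative degree $\eta$, the coaction has coefficients in $H$, so the two operators agree. If this part is nonzero, then $\chi(\eta)$ is an eigenvalue of $U_1^{-1}U_2$. If $\chi(\eta)$ is not constant on $Z$, this happens for only finitely many $\chi\in Z$.

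(2) Call $\xi\in B_\eta\ot X_\chi$ \emph{singular} if $\xi\ne0$ and $\varrho(\xi)\in H\ot V(X_\chi)$. Let $E(\eta,X)$ be the set of $\tau$ such that a singular vector exists for infinitely many $\chi$ with $\chi(\eta)=\tau$. Two independent characters cannot both be constant on $Z$. So by (1), for very general $\chi$ the generators of $J(X_\chi)$ lie on one ray, and the lowest ones are singular. The same lowest degree $\eta$ occurs for infinitely many $\chi$. It remains to bound $|E(\eta,X)|$.

By \eqref{coact}, the component of $(\vartheta\ot\id)\varrho(\xi)$ of left degree $\ep$ has the form
\[ \Delta_\ep\xi+\sum_{\ep'<\ep}\chi(\ep-\ep')D_{\ep',\ep}\Delta_{\ep'}\xi. \]
Here $<$ is the componentwise partial order, and the linear maps $D_{\ep',\ep}$ are independent of $\chi$. For singular $\xi$ this expression vanishes when $\ep\ne0$. Induction on $\ep$ gives linear maps $F_\ep$, independent of $\chi$, with
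\begin{equation}\label{sing}
\Delta_\ep\xi=\chi(\ep)F_\ep\xi.
\end{equation}

Let $\tau\in E(\eta,X)$. Singular vectors exist along a whole component $\{\chi_0s^e\mid s\in\kk^\times\}$ of the locus $\chi(\eta)=\tau$. Here $e:\ZZ^2\to\ZZ$ vanishes on $\eta$, and we choose its sign so that $e(\ep)>0$ if $\mu(\ep)>\mu(\eta)$. Choose a solution $\xi(s)$ which is polynomial in $s$, with $\xi(0)\ne0$. Setting $s=0$ in \eqref{sing} shows that $\xi(0)\in S_\eta\ot X$. For $\ep=\eta$ it shows that $\xi(0)$ is an eigenvector of $F_\eta$ with eigenvalue $\tau^{-1}$. Eigenvectors for distinct eigenvalues are linearly independent, which gives the bound.
\end{proof}

\subsection{Distant roots}
In this subsection $M$ admits all reflections, $\Sigma$ meets infinitely many lines, and all $\NA(M_{\beta_n})$ are finite-dimensional. Fix $r\ge0$ and let $\gamma=-\beta_{-r}$.

\begin{lemma}\label{exist}
There is $\tau\in\kk^\times$ such that, for all $\chi$ on the irreducible curve $Z_\gamma=\{\chi\mid\chi(\gamma)=\tau\}$, the component of degree $\gamma$ of $J^1(V_1(\kk_\chi))$ has the composition factor $(M_\gamma)_\chi$.
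\end{lemma}
\begin{proof}
Reflect successively at $\delta_l=-\beta_{1-l}$, $1\le l\le r$. We reach a pair $M'$ having $M_\gamma$ as an entry. Let $\Lambda_l$ be the top component of $\NA(M_{\delta_l})$. Let $\Omega=\Lambda_1\ot\dots\ot\Lambda_r$, of degree $\omega$. By (N2) and (N3),
\begin{equation}\label{shift}
[B]=[\NA(M')][\Omega].
\end{equation}
Since $M_\gamma$ is irreducible and $\Omega$ is one-dimensional, $c^2$ acts on $M_\gamma\ot\Omega_\chi$ by a scalar $\chi(\gamma)/\tau$. This defines $\tau$.

Let $\chi\in Z_\gamma$ be very general, and apply the same reflections to the triple $(M_1,M_2,\kk_\chi)$. No $\chi(\delta_l)$ is constant on $Z_\gamma$. So by (S1), the $l$-th step tensors the third entry with $\Lambda_l$, and the final third entry is $\Omega_\chi$. By Lemma \ref{inv}, $(\ad B)(\kk_\chi)$ and $(\ad\NA(M'))(\Omega_\chi)$ have the same class in each degree. By \eqref{shift}, so do the two standard modules, and hence their radicals. The radical for $M'$ contains $M_\gamma\ot\Omega_\chi$ by (N4). Therefore $M_\gamma\ot\Omega_\chi$ is a composition factor of $J(\kk_\chi)_{\omega+\gamma}$.

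By Lemma \ref{curves}(1), $J(\kk_\chi)$ is generated in degrees $n\gamma$ with $n\ge1$. By \eqref{shift}, $B_\omega\cong\Omega$, and $B_{\omega-l\gamma}=0$ for $l\ge1$. So $J(\kk_\chi)_{\omega+\gamma}$ is a quotient of $\Omega\ot J(\kk_\chi)_\gamma$, and $(M_\gamma)_\chi$ is a composition factor of $J(\kk_\chi)_\gamma$. By (S1) and \eqref{stages}, the claim holds for very general $\chi\in Z_\gamma$.

Finally, the condition is closed. Indeed, the action and the coaction of $H$ generate a finite-dimensional algebra of operators on $B_\gamma$. Let $\mathsf e$ be a primitive idempotent belonging to $M_\gamma$. The condition says that the Shapovalov map has determinant zero on $\mathsf eB_\gamma$.
\end{proof}

Write $\eta=a(\eta)\gamma+b(\eta)\al_1$ with rational coefficients. Let $d$ be the top degree of $\NA(M_1)$. The elements of $\Sigma_+$ with $b<0$ are multiples of $\delta_1,\dots,\delta_r$. So
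\[ W=\sum_{\eta\in\Sigma_+,\ b(\eta)<0}|b(\eta)| \]
is finite, and $b\ge-W$ on $\supp B$ by Prop.~\ref{factor}. Put
\[ \mathcal N=\{\eta\in\Sigma_+\mid 0<a(\eta)\le1,\ \ 0<|b(\eta)|\le W+d+1\}. \]
Let $o(\eta)$ be the order of $\eta$ in $\ZZ^2/(\ZZ\al_1+\ZZ\gamma)$, with its $p$-part removed if $\kk$ has characteristic $p>0$.

\begin{propo}\label{crit}
If $(2+\dim M_1)\sum_{\eta\in\mathcal N}\sigma(\eta)/o(\eta)<1$, then $M_\gamma$ centralizes $M_1$.
\end{propo}
\begin{proof}
Let $\Lambda$ be the top component of $\NA(M_1)$. We first look for $\chi\in Z_\gamma$ with $\chi(\al_1)=1$ such that $\varphi_{V_1(X_\chi)}$ is invertible in relative degree $\eta'$ in each of the three cases
\begin{equation}\label{three}
(X,\eta')=(\kk,\gamma-\al_1),\quad(M_1,\gamma-\al_1),\quad(\Lambda^*,\gamma+(d+1)\al_1).
\end{equation}

In each case the determinant vanishes on a union of irreducible curves $Z$. By (S2), $\chi(\al_1)$ is not constant on $Z$. So by (S1) and \eqref{stages}, Lemma \ref{curves}(2) applies to $Z$. It gives $\eta\in\Sigma_+$ with $\eta'\in q\eta+\supp B$ and $\chi(\eta)\in E(\eta,X)$ on $Z$. The vector $\eta$ is not a multiple of $\al_1$. It is not a multiple of $\gamma$ either, since $\eta'-n\gamma\notin\supp B$ for all $n\ge1$. As $a\ge0$ and $b\ge-W$ on $\supp B$, we get $\eta\in\mathcal N$.

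The points of $Z_\gamma$ with $\chi(\al_1)=1$ form a coset of the finite group $\Hom(\ZZ^2/(\ZZ\al_1+\ZZ\gamma),\kk^\times)$. On this coset, $\chi(\eta)$ takes any given value with frequency at most $1/o(\eta)$. By the assumption and the bound on $|E(\eta,X)|$, some point $\chi$ of the coset avoids all the curves $Z$. We fix this $\chi$.

Since $\kk_\chi$ centralizes $M_1$, it is a quotient of $V_1(\kk_\chi)$ in $\YD(A_1)$. Let $U=J^1(\kk_\chi)$. We compare $U$ with the three cases of \eqref{three}, using that $\varphi$ is natural and that invertibility in a given degree passes to subquotients.

The first case gives $U_{\gamma-\al_1}=0$.

The kernel of $V_1(\kk_\chi)\to\kk_\chi$ is generated by its lowest component, so it is a quotient of $V_1((M_1)_\chi)$. By the second case and the snake lemma, $U_\gamma\cong J^1(V_1(\kk_\chi))_\gamma$. By Lemma \ref{exist}, $(M_\gamma)_\chi$ is a composition factor of $U_\gamma$.

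The dual of $V_1(\kk_{\chi^{-1}})$ contains $\kk_\chi$. By (N3), this dual is generated by its lowest component $(\Lambda^*)_\chi$, of degree $-d\al_1$. So $\kk_\chi$ is a subquotient of $V_1((\Lambda^*)_\chi)$, and the third case gives $U_{\gamma+\al_1}=0$.

Now view $U$ as an object of $\YD(A_1)$. The algebra $\NA(M_1)$ is generated and cogenerated in degree one, so it acts and coacts trivially on $U_\gamma$. Thus $U_\gamma$ is a quotient of $V_1(U_\gamma)$, so $(\ad M_1)(U_\gamma)=0$. By (N4), $U_\gamma$ centralizes $M_1$. Hence so do $(M_\gamma)_\chi$ and $M_\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{two}}
Suppose that the theorem fails, and take $M$ and $g$ as in Prop.~\ref{periodic}. Let $\kappa>1$ be an eigenvalue of $g$. The pair $M$ is sparse, so it admits all reflections. Moreover $\sigma$ is bounded, and each line contains a bounded number of elements of $\Sigma$. Hence the algebras $\NA(M_{\beta_n})$ have bounded dimension.

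The directions of $\Sigma$ accumulate only at the two eigenlines of $g$. The orbit of $\beta_1$ accumulates at both boundary rays of the open quadrant, cut out by these lines, which contains $\beta_1$. So the $\beta_n$ enumerate in order all directions of $\Sigma$ in this quadrant. Replacing $g$ by $g^{-1}$ if necessary, we have $g\beta_n=\beta_{n+s}$ for some $s>0$.

Let $\gamma=-\beta_0$ and $\beta=g^n\beta'$, where $\beta'\in\{\beta_1,\beta_2\}$ and $n$ is large. Say $\beta=\beta_m$. We apply Prop.~\ref{crit} to the reflected pair with base $\{\beta_m,-\beta_{m-1}\}$, in which $\beta$ plays the role of $\al_1$. Constants $C$ are now independent of $n$. Put $j=\det(\beta_0,\beta)>0$.

In characteristic $p$, choose $p^e$ larger than $\det(\beta_0,\beta_1)$ and $\det(\beta_0,\beta_2)$, and use only those $n$ with $g^n\equiv1\pmod{p^e}$. Then the $p$-part of $j$ is bounded.

The eigenlines are irrational. So for fixed nonzero $v,v'\in\ZZ^2$ we have $|\det(v,g^lv')|\le C\kappa^{|l|}$ for all $l$, and $|\det(v,g^lv')|\ge\kappa^{|l|}/C$ for large $|l|$. In particular $j\ge\kappa^n/C$, and
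\[ W\le\frac Cj\sum_{l=1}^{m-1}\det(\beta_0,\beta_l)\le C. \]

Write the elements of $\Sigma$ as $\eta=g^l\eta_0$, with $\eta_0$ in a finite set. Then
\[ |a(\eta)|=|\det(\eta_0,g^{n-l}\beta')|/j,\qquad|b(\eta)|=|\det(\gamma,g^l\eta_0)|/j. \]
For $\eta\in\mathcal N$ both numbers are bounded, which forces $-C\le l\le n+C$. Thus $|\mathcal N|\le Cn$. If $l\ge n/2$, then $0<|a(\eta)|\le C\kappa^{-n/2}$. If $l\le n/2$, then $0<|b(\eta)|\le C\kappa^{-n/2}$. The order of $\eta$ modulo $\ZZ\beta+\ZZ\gamma$ is a common denominator of $a(\eta)$ and $b(\eta)$, and it divides $j$. Therefore $o(\eta)\ge\kappa^{n/2}/C$, and
\[ (2+\dim M_\beta)\sum_{\eta\in\mathcal N}\frac{\sigma(\eta)}{o(\eta)}\le Cn\kappa^{-n/2}. \]

For large $n$, Prop.~\ref{crit} shows that $M_\gamma=M_2$ centralizes both $M_{\beta_{ns+1}}$ and $M_{\beta_{ns+2}}$. Up to duality these are the two entries of an iterated reflection of $M$. So $M_1$ is a subquotient of a tensor product of copies of them and of their duals. Hence $M_2$ centralizes $M_1$. Then $c_0=0$ and $\beta_{-1}=-\beta_1$, which is impossible because these vectors lie in the same open quadrant.\qed

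\begin{thebibliography}{EGNO}

\bibitem[A]{A} N.~Andruskiewitsch, \emph{On pointed Hopf algebras over nilpotent groups}, arXiv:2104.04789.

\bibitem[AAH1]{AAH1} N.~Andruskiewitsch, I.~Angiono, I.~Heckenberger, \emph{On finite GK-dimensional Nichols algebras over abelian groups}, Mem. Amer. Math. Soc. \textbf{271} (2021); arXiv:1606.02521.

\bibitem[AAH2]{AAH2} N.~Andruskiewitsch, I.~Angiono, I.~Heckenberger, \emph{On finite GK-dimensional Nichols algebras of diagonal type}, Contemp. Math. \textbf{728} (2019); arXiv:1803.08804.

\bibitem[AHS]{AHS} N.~Andruskiewitsch, I.~Heckenberger, H.-J.~Schneider, \emph{The Nichols algebra of a semisimple Yetter--Drinfeld module}, Amer. J. Math. \textbf{132} (2010).

\bibitem[AG]{AG} I.~Angiono, A.~Garc\'ia Iglesias, \emph{Finite GK-dimensional Nichols algebras of diagonal type and finite root systems}, arXiv:2212.08169.

\bibitem[CH]{CH} M.~Cuntz, I.~Heckenberger, \emph{Finite Weyl groupoids}, J. Reine Angew. Math. \textbf{702} (2015).

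\bibitem[CL]{CL} M.~Cuntz, S.~Lentner, \emph{A simplicial complex of Nichols algebras}, Math. Z. \textbf{285} (2017).

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych, V.~Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.

\bibitem[GH]{GH} M.~Gra\~na, I.~Heckenberger, \emph{On a factorization of graded Hopf algebras using Lyndon words}, J. Algebra \textbf{314} (2007).

\bibitem[H]{H} I.~Heckenberger, \emph{The Weyl groupoid of a Nichols algebra of diagonal type}, Invent. Math. \textbf{164} (2006).

\bibitem[HS]{HS} I.~Heckenberger, H.-J.~Schneider, \emph{Hopf algebras and root systems}, Amer. Math. Soc., 2020.

\bibitem[HV]{HV} I.~Heckenberger, L.~Vendramin, \emph{The classification of Nichols algebras over groups with finite root system of rank two}, J. Eur. Math. Soc. \textbf{19} (2017); arXiv:1311.2881.

\bibitem[HY]{HY} I.~Heckenberger, H.~Yamane, \emph{Drinfel'd doubles and Shapovalov determinants}, Rev. Un. Mat. Argentina \textbf{51} (2010).

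\bibitem[KK]{KK} V.~Kac, D.~Kazhdan, \emph{Structure of representations with highest weight of infinite-dimensional Lie algebras}, Adv. Math. \textbf{34} (1979).

\bibitem[Kh]{Kh} V.~Kharchenko, \emph{A quantum analog of the Poincar\'e--Birkhoff--Witt theorem}, Algebra and Logic \textbf{38} (1999).

\bibitem[RS]{RS} D.~Radford, H.-J.~Schneider, \emph{On the simple representations of generalized quantum groups and quantum doubles}, J. Algebra \textbf{319} (2008).

\end{thebibliography}

\end{document}
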